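\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{corC}{Corollary 3}
\newtheorem*{prpD}{Proposition 4}
\newtheorem*{thmE}{Theorem 5}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Syp}{\mathrm{Sp}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\St}{\mathcal{P}}
\newcommand{\abs}[1]{\vert #1\vert}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Positively curved exotic spheres with prescribed isometry group}
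\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact Lie group is the isometry group of an exotic
sphere with positive sectional curvature. The examples are quotients of
Gromoll-Meyer type, and their symmetry rank can grow like the cube root
of the dimension. Thus neither a fixed nor a logarithmic amount of symmetry
forces a positively curved homotopy sphere to be standard.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we construct exotic spheres that have both positive sectional
curvature and arbitrarily large symmetry groups.
The oriented homotopy spheres of dimension $n\ge 5$ form a finite abelian
group $\Theta_n$. Kervaire and Milnor \cite{km} showed that they can all be
stably framed and that the framed bordism class defines a homomorphism
\begin{gather*}
  P:\Theta_n\to \coker J_n=\pi_n^s/\im J .
\end{gather*}
Its kernel consists of the boundaries of parallelizable manifolds.
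In particular, $\Sigma$ is exotic if $P(\Sigma)\neq 0$.

In 1974 Gromoll and Meyer \cite{gm} found a metric with $\sec\ge 0$ on an exotic
$7$-sphere by writing it as a quotient of $\Syp(2)$. Grove and Ziller \cite{gz}
and Goette, Kerin and Shankar \cite{gks} later obtained $\sec\ge0$ on all
exotic $7$-spheres. Dur\'an, P\"uttmann and Rigas \cite{dpr} described
these spheres as quotients of $\Sph^3$-principal bundles over $\Sph^7$ and
studied their symmetries, and Speran\c{c}a \cite{sp} gave such models in higher
dimensions. In 2026 He, Liu and Yau \cite{hly} used the models of \cite{dpr}
to construct metrics with $\sec>0$ on all exotic $7$-spheres. Their method was
extended in \cite{dhz,gg1}, and Galaz-Garc\'{\i}a \cite{gg2,gg3} deduced that
positively curved exotic spheres exist in infinitely many odd and even dimensions.

Most of the structure theory of positive curvature, on the other hand, assumes
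symmetry. A positively curved homotopy sphere of maximal symmetry rank is standard
\cite{gs}, the exotic Kervaire spheres have no metric with $\sec\ge0$ invariant
under their cohomogeneity one actions \cite{gvwz}, and Wilking \cite{w1,w2}
determined the homotopy type of simply connected positively curved manifolds with
large isometry groups. For rational invariants surprisingly little symmetry is
needed. Kennard \cite{ke} worked with tori of logarithmic rank, and by Kennard,
Wiemeler and Wilking \cite{kww} a torus of rank five forces positive Euler
characteristic in every even dimension. It is therefore natural to ask whether
a hypothesis of this kind also excludes exotic differentiable structures.
It does not, whatever the group.

\begin{thmA}
Every compact Lie group is the full isometry group of a metric with $\sec>0$
on exotic spheres of infinitely many dimensions. More precisely, for each prime
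$p\ge5$ there is an exotic sphere of dimension $2p(p-1)^2-1$ on which every
closed subgroup of $\Syp(p-3)$ occurs in this way.
\end{thmA}

The spheres are detected by the classes $\alpha_1\in\pi^s_{2p-3}$ and
$\beta_1\in\pi^s_{2p^2-2p-2}$ of order~$p$.

\begin{thmB}
Let $p\ge5$ be a prime, $0\le m\le p-3$, and
\begin{gather*}
  n=2p-3+(m+2)(2p^2-2p-2).
\end{gather*}
There is a homotopy sphere $\Sigma^n$ with $\sec>0$ and an effective isometric
action of $\Syp(m)$ such that the $p$-primary component of $P(\Sigma^n)$ is
$\alpha_1\beta_1^{m+2}\neq0$. The action is equivariantly homeomorphic to a linear
action on $\Sph^n$.
\end{thmB}

To our knowledge this is new even if the action is ignored: the previous
positively curved homotopy spheres with $P\neq0$ are detected at the primes
$2$ and $3$, see \cite{gg3}. For $m=p-3$ we have $n=2p(p-1)^2-1<2p^3$ and obtain:

\begin{corC}
For infinitely many $n$ there is an exotic $n$-sphere with $\sec>0$ and
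symmetry rank greater than $\sqrt[3]{n/2}-3$.
\end{corC}

We now describe the construction. Let $V$ be an $n$-dimensional orthogonal
representation of the group $\Sph^3$ of unit quaternions, $n\ge5$, with unit
sphere $S(V)$ and unit disk $D(V)$. Let
\begin{gather*}
  \theta:S(V)\to\Sph^3,\qquad \theta(qx)=\theta(x)\quad\text{for all } q\in\Sph^3,
\end{gather*}
be a smooth invariant map. Then $\sigma(x)=\theta(x)x$ is a diffeomorphism of
$S(V)$ with inverse $x\mapsto\theta(x)^{-1}x$, and we get a homotopy sphere
\begin{gather*}
  \Sigma_\theta:=D(V)\cup_\sigma D(V).
\end{gather*}
A closed subgroup $K\subset\OO(V)$ is called a \emph{symmetry group of $\theta$}
if it commutes with $\Sph^3$ and leaves $\theta$ invariant. It then acts on
$\Sigma_\theta$, linearly on both disks.

\begin{prpD}
If $K$ is a symmetry group of $\theta$ then $\Sigma_\theta$ has a
$K$-invariant metric with $\sec>0$.
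\end{prpD}

The idea behind this metric is that of He, Liu and Yau \cite{hly}. The models in
\cite{dpr,sp,hly,gg2,gg3} use maps with $\theta(qx)=q\theta(x)\bar q$, but
Hopf twists and invariant transition maps have already been used for homotopy
$9$-spheres in \cite{cdnz,hly9}. We include a proof because we need the
invariance under $K$; it requires no gluing theorem.

The real problem is to find maps $\theta$ with large symmetry groups for which
$\Sigma_\theta$ is exotic. Our first tool is a formula for $P(\Sigma_\theta)$.
Let $\Sph^3$ act on $\Sph^7\subset\H^2$ by left multiplication and put
\begin{gather*}
  E:=\bigl(\Sph^7\times S(V)\bigr)/\Sph^3,\qquad
  \theta_E:E\to\Sph^3,\quad [z,x]\mapsto\theta(x).
\end{gather*}
This is an $\Sph^{n-1}$-bundle over $\Sph^4$. We write $E_+$ for $E$ with a
disjoint base point.

\begin{thmE}
Localize at a prime $p\ge5$. There is a stable map $e:\Sph^{n+3}\to E_+$ of degree
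$\pm1$ such that
\begin{gather*}
  P(\Sigma_\theta)=\pm\,\theta_E\circ e \quad\text{in } \coker J_n
\end{gather*}
whenever $\theta$ is null-homotopic as a map of spaces.
\end{thmE}

The null-homotopy is of course not required to be invariant. With Theorem\,5
a single Steenrod operation produces a sphere with invariant $\alpha_1\beta_1$.
Each further factor $\beta_1$ can be represented by an $\Syp(1)$-invariant map.
The use of such compositions to construct smooth actions goes back to
Bredon \cite{br}, and circle actions on spheres with invariant $\beta_1$ are due
to Schultz, see \cite{sch}. Our second tool passes from $\Syp(1)^m$ to $\Syp(m)$:
at primes $p>m$, a stable map that is invariant under $\Syp(1)^m$ and under
permutations of the factors can be made invariant under all of $\Syp(m)$.
This rests on Oliver's solution of the Conner conjecture \cite{ol}.

We do not know whether the exponent $\tfrac13$ in Corollary\,3 is optimal. Nor do
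we answer the question in \cite{gg3} whether all homotopy spheres with positive
scalar curvature admit $\sec>0$.

\bigskip

\section{The spheres $\Sigma_\theta$ as quotients of principal bundles}
\label{bundles}
Fix $\theta$ and a symmetry group $K$. We use polar coordinates
$(t,x)\in[0,t_2]\times S(V)$ on $\Sph^n$, where the length $t_2>\tfrac\pi2$ will be
chosen in section\,\ref{metrics}. Let $Q_\theta\to\Sph^n$ be the bundle obtained
from $\{t<t_2\}\times\Sph^3$ and $\{t>0\}\times\Sph^3$, with fiber coordinates
$u_0$ and $u_1$, by the identification
\begin{gather*}
  u_1=u_0\,\overline{\theta(x)} .
\end{gather*}
In both charts we define actions of $\Sph^3$, $\Sph^3$ and $K$ by
\begin{gather*}
  q\bullet(t,x,u)=(t,x,qu),\quad q\star(t,x,u)=(t,qx,qu),\quad
  k\cdot(t,x,u)=(t,kx,u).
\end{gather*}
They are well defined because $\theta$ is invariant under $\Sph^3$ and $K$.
The $\bullet$-action makes $Q_\theta$ a principal bundle. The $\star$-action is
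free and commutes with $K$; it plays the role of the Gromoll-Meyer action.

\begin{lem}
\label{quotient}
The quotient of $Q_\theta$ by the $\star$-action is $K$-equivariantly
diffeomorphic to $\Sigma_\theta$ and $K$-equivariantly homeomorphic to
$S(\R\oplus V)$.
\end{lem}

\begin{proof}
The maps $(t,x,u_i)\mapsto(t,y_i)$ with $y_i=\bar u_ix$ identify the quotients of
the two charts with open disks. On the overlap we have
$y_1=\theta(x)\bar u_0x=\theta(y_0)y_0=\sigma(y_0)$. The radial extension of $\sigma$
to $D(V)$ is a $K$-equivariant homeomorphism, which proves the second claim.
\end{proof}

Let $\chi(t)$ be a smooth function with $\chi=0$ near $0$ and $\chi=1$ for
$t\ge\tfrac\pi8$, and set
\begin{gather*}
  \omega:=du_0\,\bar u_0+\chi(t)\,u_0\,(d\bar\theta\,\theta)\,\bar u_0 .
\end{gather*}

\begin{lem}
\label{connection}
The $\Imag\H$-valued form $\omega$ is a principal connection on $Q_\theta$ which
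equals the product connection $du_1\,\bar u_1$ for $t\ge\tfrac\pi8$. The quadratic
form $\abs{\omega}^2$ is invariant under the $\star$-action and under $K$.
\end{lem}

\begin{proof}
We have $du_1\,\bar u_1=du_0\,\bar u_0+u_0(d\bar\theta\,\theta)\bar u_0$. The form
$d\bar\theta\,\theta$ is invariant under $\Sph^3$ and $K$. Hence $K$ preserves
$\omega$, and both $q\,\bullet$ and $q\,\star$ pull $\omega$ back to $q\omega\bar q$.
\end{proof}

\bigskip

\section{Invariant metrics of positive curvature}
\label{metrics}
We will use the following result on connection metrics with short fibers.

\begin{thm}[{\cite[Proposition 3.1]{hly}, see also \cite[section 4.1]{gg1}}]
\label{HLY}
Let $\omega$ be a connection on an $\Sph^3$-principal bundle over a compact
manifold $(B,g)$, possibly with boundary, with $\sec>0$. There is a constant
$\Lambda$ with the following property. If $\varphi$ is a smooth function on $B$
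with $\Hess\varphi\ge\Lambda g$ then the metric
$g+\varepsilon e^{-\varepsilon\varphi}\abs{\omega}^2$ on the total space has $\sec>0$
for all sufficiently small $\varepsilon>0$.
\end{thm}

We equip $Q_\theta$ with a metric of the form
\begin{gather}
\label{metric}
  dt^2+F(t)^2g_{S(V)}+r(t)^2\abs{\omega}^2,\qquad
  r^2=\varepsilon e^{-\varepsilon\varphi(t)} .
\end{gather}
Let $\Lambda$ be the constant of Theorem\,\ref{HLY} for our connection over the
round ball $\{t\le\tfrac\pi4\}$. Choose $A\ge\max(1,\sqrt2\Lambda)$, and $c\ge1$
with $\abs{\zeta x}\le c\abs{\zeta}\abs{x}$ for the infinitesimal action of
$\zeta\in\Imag\H$ on $V$. Define $s_0\in\,]0,\tfrac\pi2[$ by $\cos s_0=1/(2Ac^2)$, and
fix a smooth function $\kappa:[0,s_0]\to[0,1]$ that is $0$ near $0$ and $1$ near
$s_0$. Finally, choose $t_1$ with $(t_1-\tfrac\pi2)\cos s_0>1$ and put
$t_2=t_1+\delta s_0$, where $0<\delta<1$. We take smooth functions $F$ and $\varphi$
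with the following properties:
\begin{itemize}
\item
  $F=\sin t$ on $[0,\tfrac\pi2]$, \ $F''<0$ on $[\tfrac\pi2,t_1]$, \ and
  $F=\delta\sin\tfrac{t_2-t}{\delta}$ on $[t_1,t_2]$.
\item
  $\varphi=-A\cos t$ on $[0,\tfrac\pi4]$, \ $\varphi''\ge0$ on $[\tfrac\pi4,t_1]$, \ and
  $\varphi'=A\kappa\bigl(\tfrac{t_2-t}{\delta}\bigr)$ on $[t_1,t_2]$.
\end{itemize}
Such an $F$ exists because the slope of its chord over $[\tfrac\pi2,t_1]$ lies
strictly between the prescribed derivatives $0$ and $-\cos s_0$ at the end points.
The metric (\ref{metric}) is smooth at both poles, and by Lemma\,\ref{connection}
it is invariant under $\star$ and $K$. We write $a_+=\max(a,0)$.

\begin{lem}
\label{inequalities}
If $\delta$ is small then on $[\tfrac\pi4,t_2]$ we have
\begin{gather*}
  -\frac{F''}{F}>\frac{c^2}{2}F^2(-\varphi'')_+ ,\qquad
  \frac{1-F'^2}{F^2}>c^2F\,(-F'\varphi')_+ ,
\end{gather*}
where the left hand sides are extended continuously to $t_2$.
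\end{lem}

\begin{proof}
Note that $F\le1$ and $0\le\varphi'\le A$. On $[\tfrac\pi4,t_1]$ the first right hand
side vanishes, and on $[\tfrac\pi4,\tfrac\pi2]$ so does the second. On
$[\tfrac\pi2,t_1]$ we have $\abs{F'}\le\cos s_0\le\tfrac12$, so the two sides of the
second inequality are at least $\tfrac34$ and at most $\tfrac12$, respectively.
On $[t_1,t_2]$ both left hand sides equal $\delta^{-2}$ and both right hand sides
are $O(\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition\,4]
Fix $\delta$ as in Lemma\,\ref{inequalities}. By Lemma\,\ref{quotient} and O'Neill's
formula it suffices to show that, for small $\varepsilon$, all planes perpendicular
to the $\star$-orbits have positive curvature. For $t\le\tfrac\pi4$ this follows from
Theorem\,\ref{HLY}, since there $\Hess\varphi=A\cos t\cdot g\ge\Lambda g$.
Near $t=t_2$ the metric is a product of round metrics. Over this pole the
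$\star$-orbit is the fiber, and the planes in question have curvature $\delta^{-2}$.

For $\tfrac\pi4\le t<t_2$ the metric is a doubly warped product in the
coordinates $(t,x,u_1)$. Write tangent vectors as $\lambda\partial_t+X+Y$ with $X$
tangent to $S(V)$ and $Y$ tangent to $\Sph^3$, and measure lengths with
(\ref{metric}). Suppose that such a vector is perpendicular to the action fields
$\zeta x+\zeta u_1$. Choosing $\zeta$ with $\zeta u_1=Y$ we get
$\abs{Y}^2=-\langle X,\zeta x\rangle$, and hence
\begin{gather}
\label{horizontal}
  \abs{Y}\le \frac{cF}{r}\,\abs{X}.
\end{gather}
Therefore a plane perpendicular to the orbit has a basis
$\lambda\partial_t+X_1+Y_1$, $X_2+Y_2$ with $X_2\neq0$, $X_1\perp X_2$ and
$(\lambda,X_1)\neq0$. Its unnormalized curvature is
\begin{multline*}
  -\lambda^2\Bigl(\frac{F''}{F}\abs{X_2}^2+\frac{r''}{r}\abs{Y_2}^2\Bigr)
  +\frac{1-F'^2}{F^2}\abs{X_1}^2\abs{X_2}^2+\frac{1-r'^2}{r^2}\abs{Y_1\wedge Y_2}^2\\
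  -\frac{F'r'}{Fr}\bigl(\abs{X_1}^2\abs{Y_2}^2+\abs{X_2}^2\abs{Y_1}^2\bigr).
\end{multline*}
For small $\varepsilon$ we have $\abs{r'}\le1$, and by (\ref{horizontal}) this
expression is at least
\begin{gather*}
  \Bigl(-\frac{F''}{F}-c^2F^2\Bigl(\frac{r''}{r^3}\Bigr)_+\Bigr)\lambda^2\abs{X_2}^2
  +\Bigl(\frac{1-F'^2}{F^2}-2c^2F\Bigl(\frac{F'r'}{r^3}\Bigr)_+\Bigr)
  \abs{X_1}^2\abs{X_2}^2 .
\end{gather*}
Now $r'/r^3=-\tfrac12\varphi'e^{\varepsilon\varphi}$ and
$r''/r^3=(-\tfrac12\varphi''+\tfrac\varepsilon4\varphi'^2)e^{\varepsilon\varphi}$
converge uniformly to $-\tfrac12\varphi'$ and $-\tfrac12\varphi''$ as $\varepsilon\to0$.
By Lemma\,\ref{inequalities} both coefficients are positive on the compact interval
$[\tfrac\pi4,t_2]$ once $\varepsilon$ is small.
\end{proof}

\bigskip

\section{The Kervaire-Milnor invariant of $\Sigma_\theta$}
\label{invariant}
In this section and the next, $p\ge5$ is a prime, and all stable maps and stable
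homotopy and cohomotopy groups are localized at $p$. To prove Theorem\,5 we
exhibit the mapping torus of $\sigma^{-1}$ as the coincidence set of two maps
to $\Sph^4$.

Let $\pi:\Sph^7\to\Sph^4$ be the Hopf map and $\pi_E:E\to\Sph^4$,
$[z,x]\mapsto\pi(z)$. Since a Hopf fiber is contractible in $\Sph^7$ there is a smooth
map $C:[0,1]\times\Sph^3\to\Sph^7$ with $C(\tau,q)=(1,0)$ for $\tau$ near $0$ and
$C(\tau,q)=(q,0)$ for $\tau$ near $1$. The composition $\pi\circ C$ induces a map
$\bar C:\Sph^1\times\Sph^3\to\Sph^4$, where $\Sph^1=\R/\Z$. This map has degree $\pm1$
because the boundary map $\pi_4(\Sph^4)\to\pi_3(\Sph^3)$ is an isomorphism. Put
\begin{gather*}
  \gamma:\Sph^1\times E\to\Sph^4,\quad \gamma=\bar C\circ(\id\times\theta_E),\qquad
  T:=\{\pi_E=\gamma\}\subset\Sph^1\times E .
\end{gather*}

\begin{lem}
\label{torus}
The map $(\pi_E,\gamma)$ is transverse to the diagonal of $\Sph^4\times\Sph^4$.
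If $\theta$ is null-homotopic then $T$ is diffeomorphic to
$(\Sph^1\times\Sph^{n-1})\,\#\,(\pm\Sigma_\theta)$ and $\pi_E\vert_T$ is null-homotopic.
\end{lem}

\begin{proof}
Varying $z$ with $(\tau,x)$ fixed moves $\pi_E$ submersively and does not move
$\gamma$. This proves transversality. The map
\begin{gather*}
  \Phi:[0,1]\times S(V)\to T,\quad (\tau,x)\mapsto\bigl(\tau,[C(\tau,\theta(x)),x]\bigr)
\end{gather*}
is a diffeomorphism on each level of $\tau$, and $\Phi(1,x)=\Phi(0,\theta(x)^{-1}x)$.
Thus $T$ is the mapping torus of $\sigma^{-1}$. If $\theta$ is null-homotopic then
$\sigma$ preserves the orientation. It is then isotopic to a diffeomorphism
supported in a disk, which gives the connected sum decomposition.

On $T$ we have $\pi_E=\bar C(\tau,\theta(x))$, and this is constant near $\tau=0$ no
matter which map $S(V)\to\Sph^3$ is substituted for $\theta$. A null-homotopy of
$\theta$ therefore deforms $\pi_E\vert_T$ to a map that factors through $\Sph^1$.
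\end{proof}

\begin{proof}[Proof of Theorem\,5]
Let $\xi$ be the vector bundle $(\Sph^7\times V)/\Sph^3$ over $\Sph^4$, so that
$E=S(\xi)$. The Thom spectrum $M\xi$ of $\R^n-\xi$ has one cell in dimension $0$ and
one in dimension $4$. Since $\pi_3^s$ vanishes at $p$, there is a retraction
$\rho:M\xi\to\Sph^0$ onto the bottom cell.

Consider a closed manifold $M^j$ with a map $f:M\to\Sph^4$ and a stable isomorphism
$TM\cong f^*\xi$. The Pontryagin-Thom collapse, the Thom diagonal and $\rho$ give a
stable map
\begin{gather*}
  [M]:\Sph^j\to M_+\wedge M\xi\to M_+
\end{gather*}
of degree $\pm1$. We can evaluate stable cohomotopy classes of $M$ on $[M]$.
The construction has two standard properties. If $Z\subset M$ is a closed
submanifold with stably framed normal bundle and dual cohomotopy class $w$, then
$Z$ inherits the structure of $M$ and $\langle w,[M]\rangle=\langle1,[Z]\rangle$.
If moreover $f\vert_Z$ is null-homotopic, then the bordism class of $Z$ in
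$\pi_*(M\xi)$ comes from the bottom cell, so $\langle1,[Z]\rangle$ is the framed
bordism class of $Z$ with some framing.

The manifolds $E$ and $M=\Sph^1\times E$ carry such structures with $f=\pi_E$.
We set $e=[E]$. Let $\iota_j$ denote the fundamental cohomotopy class of $\Sph^j$.
Stably $\Sph^4\times\Sph^4$ is a wedge of spheres, and $\pi_4^s=0$. Hence its fourth
stable cohomotopy group equals its fourth cohomology group, and the dual class of
the diagonal is $\pm\iota_4\times1\pm1\times\iota_4$. It follows that
\begin{gather}
\label{coincidence}
  \langle1,[T]\rangle=\pm\langle\pi_E^*\iota_4,[M]\rangle
  \pm\langle\gamma^*\iota_4,[M]\rangle .
\end{gather}
By Lemma\,\ref{torus} the left hand side is a framed bordism class of
$(\Sph^1\times\Sph^{n-1})\,\#\,(\pm\Sigma_\theta)$. A framed surgery on the circle
\cite[section 6]{km} turns this manifold into $\pm\Sigma_\theta$, so the class
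represents $\pm P(\Sigma_\theta)$. The first term on the right is a framed bordism
class of the fiber $\Sph^1\times\Sph^{n-1}$ of $M\to\Sph^4$. By the same surgery it
lies in $\im J$. Finally, $\bar C^*\iota_4=\pm\iota_1\times\iota_3$ since $\bar C$
has degree $\pm1$. Thus the last term in (\ref{coincidence}) equals
$\pm\langle\theta_E^*\iota_3,[E]\rangle=\pm\,\theta_E\circ e$.
\end{proof}

\bigskip

\section{Invariant maps and the class $\beta_1$}
\label{maps}
We now construct the maps $\theta$ and prove Theorem\,2. Put
\begin{gather*}
  d=2p-2,\qquad s=\tfrac{p-1}{2},\qquad l=ps,
\end{gather*}
so that $4s=d$, $4l=pd$ and $s\ge2$. Cohomology has coefficients in $\Z/p$, the
reduced powers are denoted by $\St^i$, and $y\in H^4(\HP^j)$ is the Euler class of
the tautological bundle $L$. We need two classical facts.
\begin{itemize}
\item[(T)]
  (Toda \cite{toda4}, \cite[Chapter XIII]{todabook}.) At $p$ we have $\pi_j^s=0$ for
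  even $j$ with $0<j<pd-2$. The groups $\pi^s_{d-1}$ and $\pi^s_{pd-2}$ have order $p$
  and are generated by $\alpha_1$ and $\beta_1$. The class $\alpha_1$ is detected by
  $\St^1$ and comes from a map $\alpha_1:\Sph^{d+2}\to\Sph^3$. The products
  $\alpha_1\beta_1^j$ with $1\le j\le p-1$ are nonzero in $\coker J$.
\item[(S)]
  (Serre \cite{serre}, \cite[Chapter XIII]{todabook}.) For odd $a$ the map
  $\Sph^a\to\Omega^\infty\Sigma^\infty\Sph^a$ is $((a+1)p-3)$-connected after
  localization at $p$.
\end{itemize}
In particular, $\pi_{d+1+j}(\Sph^{d+1})$ is stable at $p$ for $j<pd-2$.

\begin{lem}
\label{hmap}
There is a map $h:\Sph^d\wedge\HP^{l-1}\to\Sph^{d+1}_{(p)}$ with the following property.
Let $s\le j\le l-1$ and let $f:\Sph^{4l-1}\to\HP^j$ be a stable map such that
$\St^{p-1}(y^s)\neq0$ in the mapping cone of $f$. Then the stable class $h\circ f$ is a
nonzero multiple of $\beta_1$.
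\end{lem}

\begin{proof}
On $\Sph^d\wedge\HP^s$ let $h$ be the collapse onto the top cell $\Sph^{2d}$ followed by
a suspension of $\alpha_1$. The obstruction to extending $h$ over the cell of dimension
$d+4i$, $s<i\le l-1$, lies in the stem $4i-2\le pd-6$ of $\Sph^{d+1}_{(p)}$. This group
vanishes by (S) and (T). So $h$ exists.

The class $h\circ f$ lies in $\pi^s_{pd-2}$. If it were zero then the stable map
$h:\HP^j\to\Sph^1$ would extend over the mapping cone of $f$. In the mapping cone of
this extension, $\St^1$ sends the class $\iota$ of degree one to a nonzero multiple of
the suspension of $y^s$. The Adem relations give
$(\St^1)^{p-1}=(p-1)!\,\St^{p-1}$, so $(\St^1)^p\iota\neq0$. But they also give
$(\St^1)^p=0$.
\end{proof}

Let $\eta:\Sph^{4l-1}\to\HP^{l-1}$ be the Hopf map. We also need the manifold $E$ for
the representation $\H^{l-1}$ together with its projection
\begin{gather*}
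  \mu:E_0:=\bigl(\Sph^7\times S(\H^{l-1})\bigr)/\Sph^3\to\HP^{l-2}.
\end{gather*}
Note that $E_0$ has dimension $4l-1$.

\begin{cor}
\label{twobetas}
The stable class $\beta:=h\circ\eta$ is a nonzero multiple of $\beta_1$. So is
$h\circ\mu\circ e_0$ for every stable map $e_0:\Sph^{4l-1}\to (E_0)_+$ of degree $\pm1$.
\end{cor}

\begin{proof}
On classes of degree $d$ in a space, $\St^{p-1}$ is the $p$-th power. The mapping cone
of $\eta$ is $\HP^l$, where $(y^s)^p=y^l\neq0$. The mapping cone of $\mu$ is the Thom
space of $L\oplus L$ over $\HP^{l-2}$. Its Thom class $u$ restricts to $y^2$ and
satisfies $u^2=uy^2$. Hence $uy^{s-2}$ restricts to $y^s$, and
$(uy^{s-2})^p=uy^{l-2}$ is the top class. The map $e_0$ induces a stable map from the
mapping cone of $\mu\circ e_0$ to this Thom space. It is the identity on $\HP^{l-2}$
and an isomorphism on $H^{4l}$. Thus Lemma\,\ref{hmap} applies in both cases.
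\end{proof}

For the rest of this section let $K=\Syp(m)$ with $m\le p-3$. Let $H=\Syp(1)^m$ be the
subgroup of diagonal matrices and $N=H\rtimes\mathfrak S_m$ the subgroup generated by
$H$ and the permutation matrices.

\begin{lem}
\label{descent}
For every finite $K$-CW complex $X$ the orbit map induces an isomorphism
$\pi_s^*(X/K)\to\pi_s^*(X/H)^{\mathfrak S_m}$ of $p$-local stable cohomotopy groups.
\end{lem}

\begin{proof}
Since $m!$ is prime to $p$, taking $\mathfrak S_m$-invariants is exact. Hence
$Y\mapsto\pi_s^*(Y/\mathfrak S_m)$ and $Y\mapsto\pi_s^*(Y)^{\mathfrak S_m}$ are cohomology
theories on finite $\mathfrak S_m$-complexes. The natural map between them is an
isomorphism on orbits and thus in general. This gives
$\pi_s^*(X/N)\cong\pi_s^*(X/H)^{\mathfrak S_m}$.

In the same way, $\pi_s^*(X/K)\to\pi_s^*(X/N)$ is an isomorphism for all $X$ if it is one
for all orbits $X=K/K'$. We therefore have to show that $K'\backslash K/N$ is
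$\Z/p$-acyclic; being a finite complex it then has the $p$-local stable cohomotopy of
a point. The flag manifold $K/H$ has $m!$ cells, all of even dimension, and
$\mathfrak S_m$ acts freely on it. So $H^*(K/N)=H^*(K/H)^{\mathfrak S_m}$ is concentrated
in even degrees and $K/N$ has Euler characteristic $1$. Thus $K/N$ is $\Z/p$-acyclic.
By Oliver's theorem \cite{ol}, the orbit space of a smooth action of a compact Lie
group on a compact $\Z/p$-acyclic manifold is $\Z/p$-acyclic. We apply this to the
action of $K'$ on $K/N$.
\end{proof}

Let $K$ act on the space $W$ of quaternionic $m\times l$ matrices by left
multiplication and put
\begin{gather*}
  a=2p^2-3=(d+1)+(pd-2),\qquad U=\R^{a-2m}\oplus W .
\end{gather*}
Here $K$ acts trivially on the first summand, and $\dim U=a+m(pd-2)$. The one-point
compactifications $\Sph^W$ and $\Sph^U$ are finite $K$-CW complexes \cite{il}.

\begin{lem}
\label{psi}
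There is a based map $\psi:\Sph^U/K\to\Sph^{d+1}_{(p)}$ whose composition with the orbit
map $\Sph^U\to\Sph^U/K$ has stable class $\pm\beta^{m+1}$.
\end{lem}

\begin{proof}
The orbit map $\Sph^{\H^l}\to\Sph^{\H^l}/\Syp(1)$ is the suspension of $\eta$. So $h$
defines a stable map $\Sph^{\H^l}/\Syp(1)\to\Sph^2$ that pulls back to $\beta$.
Splitting $W$ into its rows and taking the $m$-fold smash power we obtain a stable map
\begin{gather*}
  \Sph^W/H=\bigl(\Sph^{\H^l}/\Syp(1)\bigr)^{\wedge m}\to\Sph^{2m}
\end{gather*}
that pulls back to $\beta^m$ on $\Sph^W$. Its class is $\mathfrak S_m$-invariant because
permutations of the factors of $(\Sph^2)^{\wedge m}$ have degree one. By
Lemma\,\ref{descent} it factors through $\Sph^W/K$. Suspending $a-2m$ times gives a
stable map $\Sph^U/K\to\Sph^a$. Since $a$ is odd and
\begin{gather*}
  \dim U\le(m+1)a\le(p-2)a<(a+1)p-3,
\end{gather*}
it comes from a map of spaces $\Sph^U/K\to\Sph^a_{(p)}$ by (S). We compose this with
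$h\circ(\id\wedge\eta):\Sph^a_{(p)}\to\Sph^{d+1}_{(p)}$, which has stable class $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem\,2]
Let $V=U\oplus\H^{l-1}$, where $K$ acts only on $U$ and $\Sph^3$ acts only on
$\H^{l-1}$, by left multiplication. Then
\begin{gather*}
  \dim V=a+m(pd-2)+pd-4=(d-1)+(m+2)(pd-2)=n .
\end{gather*}
Collapsing $S(U)$ gives a $K\times\Sph^3$-equivariant map of degree $\pm1$,
\begin{gather}
\label{collapse}
  S(V)\to\Sph^U\wedge S(\H^{l-1})_+,\quad
  (w,v)\mapsto\bigl(\tfrac{w}{\abs v},\tfrac{v}{\abs v}\bigr),
\end{gather}
and hence a $K\times\Sph^3$-invariant map from $S(V)$ to
$X:=(\Sph^U/K)\wedge\HP^{l-2}$. In the $p$-local homotopy category consider the
composition
\begin{gather*}
  \vartheta:X\xrightarrow{\ \psi\wedge\id\ }\Sph^{d+1}\wedge\HP^{l-2}
  \xrightarrow{\ \Sigma h\ }\Sph^{d+2}\xrightarrow{\ \alpha_1\ }\Sph^3 .
\end{gather*}
Its pull-back to $S(V)$ is trivial, because $h$ is defined on $\Sph^d\wedge\HP^{l-1}$
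and the Hopf map $S(\H^{l-1})\to\HP^{l-2}$ is null-homotopic in $\HP^{l-1}$.

The finite complex $X$ is a double suspension, so
$[X,\Sph^3_{(p)}]=[X,\Sph^3]\otimes\Z_{(p)}$. Hence some multiple $\nu\vartheta$ with $\nu$
prime to $p$ comes from a map $X\to\Sph^3$. The pull-back of this map to $S(V)$ has
order prime to $p$ in the finite group $\pi_{n-1}(\Sph^3)$. After multiplying $\nu$ by
this order, the pull-back is null-homotopic. We approximate it by a smooth map to
$\H$, average over $K\times\Sph^3$ and project to $\Sph^3$; this does not change its
invariant homotopy class. The result is a smooth, null-homotopic, invariant map
$\theta:S(V)\to\Sph^3$ with symmetry group $K$.

By Proposition\,4 and Lemma\,\ref{quotient}, $\Sigma_\theta$ has a $K$-invariant metric
with $\sec>0$ and is equivariantly homeomorphic to $S(\R\oplus V)$. The action is
effective since it is effective on $W$.

It remains to apply Theorem\,5. The map (\ref{collapse}) induces a map
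$E_+\to\Sph^U\wedge(E_0)_+$ of degree $\pm1$. Its composition with $e$ is the suspension
of a stable map $e_0:\Sph^{4l-1}\to(E_0)_+$ of degree $\pm1$. Up to homotopy $\theta_E$ is
the composition
\begin{gather*}
  E_+\to\Sph^U\wedge(E_0)_+\to X\xrightarrow{\ \nu\vartheta\ }\Sph^3,
\end{gather*}
where the middle arrow is the smash product of the orbit map and $\mu$. With
Lemma\,\ref{psi} we conclude that at $p$
\begin{gather*}
  P(\Sigma_\theta)=\pm\,\nu\,\alpha_1\cdot\beta^{m+1}\cdot(h\circ\mu\circ e_0).
\end{gather*}
By Corollary\,\ref{twobetas} this is a unit multiple of $\alpha_1\beta_1^{m+2}$, and
replacing $\nu$ by a suitable multiple makes the unit equal to $1$. Since
$m+2\le p-1$ the class is nonzero in $\coker J$ by (T).
\end{proof}

\begin{rem}
The same proof with $U=\R^{d+1}$ and $\psi=\id$ gives a positively curved sphere of
dimension $2p^2-5$ with invariant $\alpha_1\beta_1$. Thus all the classes
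$\alpha_1\beta_1^j$ with $1\le j\le p-1$ occur. Toda's relation $\alpha_1\beta_1^p=0$
\cite{toda67} is what limits the construction to ranks of order $n^{1/3}$.
\end{rem}

\bigskip

\section{The full isometry groups}
\label{isometry}
In this section we deduce Theorem\,1 from Theorem\,2 by perturbing away superfluous
isometries. That every compact Lie group is the isometry group of some compact
manifold is due to Bedford and Dadok \cite{bd} and Saerens and Zame \cite{sz}; here we
need a version for a given action.

On a closed Riemannian manifold $(M,g)$ every symmetric $2$-tensor splits as
$b=b_0+\mathcal L_Zg$ with a unique divergence-free part $b_0$, and $b\mapsto b_0$ commutes
with isometries. By Ebin's slice theorem \cite{eb} there is a curve of metrics through
$g$, tangent to $b_0$, whose members for small nonzero parameters have as isometry
group exactly the stabilizer of $b_0$ in $\Isom(g)$.

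\begin{lem}
\label{perturb}
Let $(M,g)$ be closed and connected and let $K\subsetneq\Isom(g)$ be a closed subgroup
with a free orbit of codimension at least two. Then there are metrics $g'$ arbitrarily
$C^2$-close to $g$ with $K\subset\Isom(g')\subsetneq\Isom(g)$.
\end{lem}

\begin{proof}
Let $f\in\Isom(g)\smallsetminus K$. By the slice theorem it suffices to find a
$K$-invariant tensor $b$ with $f^*b_0\neq b_0$. Suppose there is none. Then for every
$K$-invariant $b$ we have $f^*b-b=\mathcal L_Zg$ for some vector field $Z$. If we take $Z$
perpendicular to the Killing fields, the elliptic estimate for $Z\mapsto\mathcal L_Zg$
bounds $\Vert Z\Vert_{C^1}$ by a constant multiple of $\Vert b\Vert_{C^1}$. Let $R'$ be the
linearization at $g$ of the $(4,0)$ curvature tensor $R$. Since
$R'(\mathcal L_Zg)=\mathcal L_ZR$ we get
\begin{gather*}
  \Vert f^*R'(b)-R'(b)\Vert_{C^0}\le\mathrm{const}\,\Vert b\Vert_{C^1},
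\end{gather*}
also for complex valued $b$. Insert $b=\lambda^{-2}e^{i\lambda\phi}\,v$, where $\phi$ is a real
$K$-invariant function and $v$ a real $K$-invariant symmetric tensor. As
$\lambda\to\infty$ the right hand side tends to zero. Up to a nonzero constant factor,
$R'(b)=e^{i\lambda\phi}\,\Omega+O(\lambda^{-1})$, where $\Omega$ is the Kulkarni-Nomizu product
of $d\phi^2$ and $v$. Hence $e^{i\lambda\phi\circ f}f^*\Omega-e^{i\lambda\phi}\Omega\to0$. It
follows that
\begin{gather}
\label{symbol}
  f^*\Omega=\Omega,\qquad\text{and}\qquad \phi\circ f=\phi\ \text{ wherever }\Omega\neq0 .
\end{gather}
If $d\phi\neq0$ and $Y\in\ker d\phi$ then $\Omega(\nabla\phi,Y,Y,\nabla\phi)$ is $v(Y,Y)$ times a
nonzero factor independent of $Y$. Taking $v=g$ we see that $\phi\circ f=\phi$ wherever
$d\phi\neq0$.

Let $x$ be a point of the free orbit. Invariant functions with $d\phi_x\neq0$ separate
$Kx$ from every other orbit, so $f(x)\in Kx$. Multiplying $f$ by an element of $K$ does
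not affect (\ref{symbol}), so we may assume $f(x)=x$. Then $df_x$ fixes all gradients
$\nabla\phi(x)$, that is, the whole normal space of the orbit. Every symmetric form on
$T_xM$ extends to an invariant tensor $v$, because the orbit is free. By
(\ref{symbol}), $df_x$ therefore preserves all symmetric forms on the hyperplane
$\ker d\phi_x$ and equals $\pm\id$ there. This hyperplane contains a nonzero normal
vector, so the sign is $+$. Thus $df_x=\id$ and $f=\id$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem\,1]
Let $\Sigma_\theta$ be the sphere constructed in the proof of Theorem\,2 for $m=p-3$, and
let $K$ be a closed subgroup of $\Syp(m)$. Since $l\ge m$, the space $W$ contains
matrices of rank $m$. They give free $K$-orbits in $\Sigma_\theta$ of codimension at least
two. Descending chains of compact Lie groups terminate, so among the $K$-invariant
metrics with $\sec>0$ there is one with minimal isometry group. Positive curvature is
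open in the $C^2$-topology, and hence Lemma\,\ref{perturb} shows that this group is $K$.
Finally, every compact Lie group has a faithful representation and therefore embeds
in $\Syp(p-3)$ for all large primes $p$.
\end{proof}

\begin{quest}
All spheres in Theorem\,2 have odd dimension. Do positively curved exotic spheres of
arbitrarily large symmetry rank also exist in even dimensions? Can the symmetry rank
grow linearly with the dimension?
\end{quest}

\bigskip

\end{document}
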